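\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rd}{{\R^d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[A dimension threshold for singular L\'evy measures]{Krylov--Safonov estimates for stable-like processes with singular L\'evy measures: a sharp dimension threshold}
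\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study non-divergence operators with jump kernels $\kappa(x,z)\nu(dz)$, where $\nu$ is a symmetric $\alpha$-stable L\'evy measure on $\Rd$, possibly singular, and $\kappa$ is measurable, even in $z$ and bounded between positive constants. We find that their regularity is governed by the critical dimension $D_*=d\min(1,2-\alpha)$. If convolution with $\nu$ is smoothing of dimension $D_*$, then the weak Harnack inequality, H\"older estimates and the Liouville theorem hold for every ellipticity ratio. If the support of $\nu$ has dimension less than $D_*$, then the weak Harnack inequality fails. For jumps on a circular cone in $\Rd$, $d\ge3$, each of the three properties holds for all ellipticity ratios if and only if $\alpha\ge1+1/d$. For jumps on finitely many rational hyperplanes all three fail for every $\alpha$.
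\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $\alpha\in(0,2)$ and
$$
\nu(A)=\int_{\mathbb S^{d-1}}\int_0^\infty \one_A(r\omega)\,\frac{dr}{r^{1+\alpha}}\,\mu(d\omega),
$$
where $\mu$ is a finite symmetric measure which is not concentrated on a hyperplane. The support of $\nu$ is a closed cone $S$. By $\dim S$ we mean the upper box dimension of $S\cap B_1$, where $B_r=B(0,r)$. Put $\delta_f(x,z)=f(x+z)+f(x-z)-2f(x)$ and
\begin{equation}\label{op}
\calL^\kappa f(x)=\frac12\int\delta_f(x,z)\,\kappa(x,z)\,\nu(dz),\qquad 1\le\kappa(x,z)=\kappa(x,-z)\le\Lambda,
\end{equation}
with Borel $\kappa$. We call $\kappa$ \emph{smooth} if each of its $x$-derivatives is bounded on $\Rd\times\Rd$ and $\kappa=1$ for $z$ in a neighbourhood of $0$. Let $\calM^-f=\inf_\kappa\calL^\kappa f$ and $\calM^+f=\sup_\kappa\calL^\kappa f$.

We ask whether the class \eqref{op} has a regularity theory which does not depend on any continuity of $\kappa$. This concerns the following properties of the pair $(\nu,\Lambda)$. In them $u$ is bounded and continuous on $\Rd$, $K\ge0$, and the inequalities are understood in the viscosity sense.

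\begin{itemize}
\item[(WH)] There are $\eps,C>0$ such that if $u\ge0$ in $\Rd$ and $\calM^-u\le K$ in $B_2$, then $(\int_{B_1}u^\eps)^{1/\eps}\le C(\inf_{B_1}u+K)$.
\item[(H)] There are $\gamma,C>0$ such that if $\calM^-u\le K$ and $\calM^+u\ge-K$ in $B_2$, then $|u(x)-u(x')|\le C|x-x'|^\gamma(\|u\|_\infty+K)$ for $x,x'\in B_1$.
\item[(L)] If $u\in C_b^\infty(\Rd)$ and $\calL^\kappa u=0$ in $\Rd$ for some $\kappa$ as in \eqref{op}, then $u$ is constant.
\end{itemize}
By Lemma \ref{implications} below, (WH) implies (H), and (H) implies (L).

Let $\Phi_0,\Phi_1,\dots$ be a standard Littlewood--Paley family, so that $f=\sum_j\Phi_j*f$ and $\widehat\Phi_j$ is supported where $|\xi|\approx2^j$ for $j\ge1$. We say that $\nu$ is \emph{$D$-smoothing} if for every $\eps>0$ there are $p\in[2,\infty)$, $C>0$ and a nonzero measure $\nu_1\le\nu$, compactly supported in $\Rd\setminus\{0\}$, such that
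\begin{equation}\label{smoothing}
\|\nu_1*\Phi_j*f\|_p\le C\,2^{-j(D-\eps)/p}\|f\|_p,\qquad j\ge0,\quad f\in L^p(\Rd).
\end{equation}
For instance, the decay $|\widehat\nu_1(\xi)|\le C|\xi|^{-D/2}$ gives \eqref{smoothing} with $p=2$. Put
$$
D_*=d\min(1,2-\alpha).
$$

\begin{theorem}\label{mainthm}
(i) If $\nu$ is $D_*$-smoothing, then \textup{(WH)}, \textup{(H)} and \textup{(L)} hold for every $\Lambda\ge1$.

(ii) If $\dim S<D_*$, then there are $\Lambda$, a smooth $\kappa$ as in \eqref{op} and $u\in C_b^\infty(\Rd)$ such that
$$
0\le u\le1,\qquad \calL^\kappa u\le0\ \text{ in }\Rd,\qquad \inf u=0,\qquad \limsup_{R\to\infty}\frac1{|B_R|}\int_{B_R}u>0 .
$$
In particular, the functions $u(R\,\cdot)$ violate \textup{(WH)}.

(iii) If $\dim S<D_*$ and $\alpha<2d/(d+1)$, then there are $\Lambda$, a smooth $\kappa$ as in \eqref{op} and a nonconstant $u\in C_b^\infty(\Rd)$ with $\calL^\kappa u=0$ in $\Rd$. Thus \textup{(WH)}, \textup{(H)} and \textup{(L)} all fail.

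(iv) Suppose that $S$ lies in a finite union of hyperplanes which are rational with respect to some basis of $\Rd$ contained in $S$. Then the conclusion of (iii) holds for every $\alpha\in(0,2)$.
\end{theorem}

When the smoothing exponent equals the dimension, we obtain an exact critical index, including the endpoint.

\begin{corollary}\label{cones}
Let $D=\dim S\in[2,d)$ and let $\nu$ be $D$-smoothing. Then each of \textup{(WH)}, \textup{(H)}, \textup{(L)} holds for all $\Lambda$ if and only if $\alpha\ge2-D/d$. In particular, let
$$
\nu(A)=\int_{\R^{d-1}}\int_\R\one_A(ty,t)\,\frac{dt}{|t|^{1+\alpha}}\,\mathsf m(dy).
$$

(a) If $d\ge3$ and $\mathsf m$ is the surface measure on the unit sphere, the condition is $\alpha\ge1+1/d$.

(b) If $d\ge4$ and $\mathsf m$ is the arc length on a smooth curve $\gamma:[-1,1]\to\R^{d-1}$ with $\det(\gamma',\dots,\gamma^{(d-1)})\ne0$, the condition is $\alpha\ge2-2/d$.
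\end{corollary}

For example, in $\R^3$ jumps on a circular cone give regularity for all $\Lambda$ exactly when $\alpha\ge4/3$. Jumps on the faces of a square pyramid never do, by (iv). So dimension alone cannot replace the smoothing assumption in (i).

Our starting point is the paper of Kulczycki and Ryznar \cite{KR}. They obtained two-sided and H\"older estimates of the transition density when $\nu$ is carried by the coordinate axes and $\kappa$ equals a H\"older function $a_{ii}^\alpha(x)$ on the $i$-th axis, and they proposed a study of fine properties of processes with singular L\'evy measures. For isotropic $\nu$ and general $\kappa$, H\"older in $x$, such estimates are due to Chen and Zhang \cite{CZ}. The class \eqref{op} contains both settings. In both papers the coefficients are frozen, so the constants depend on a H\"older norm and on the time horizon. Theorem \ref{mainthm} shows that in the class \eqref{op} such a dependence can be unavoidable. In (iii) and (iv) the function $u$ is invariant under the semigroup, so the transition density satisfies
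$$
\sup_{x,x'}\ \inf_{t>0}\int|p^\kappa(t,x,y)-p^\kappa(t,x',y)|\,dy=2 .
$$
Hence even the bound $p^\kappa(t,x,y)\ge ct^{-d/\alpha}$ for $|x-y|\le t^{1/\alpha}$ cannot hold for all $t>0$.

For isotropic $\nu$, estimates with measurable $\kappa$ go back to Bass and Levin \cite{BL} and to Caffarelli and Silvestre \cite{CS}. They were extended by Kassmann, Rang and Schwab \cite{KRS} and by Schwab and Silvestre \cite{SS}. These results need a lower bound on the kernel on a set of positive Lebesgue measure, so they do not apply to singular $\nu$. For singular measures H\"older estimates are known when the coefficients are continuous or have small oscillation, see Bass and Chen \cite{BC} and Fern\'andez-Real and Ros-Oton \cite{FR}. In divergence form, on the other hand, Dyda and Kassmann \cite{DK} proved the weak Harnack inequality and H\"older estimates for kernels comparable to any $\nu$ as above; see also \cite{KKK}. Thus the threshold is a feature of the non-divergence form.

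Two recent papers are close to ours. Hao and Zhang \cite{HZ} proved Krylov estimates for singular $\nu$, even in the kinetic setting, under a condition on the radial behaviour of $\kappa$ near $z=0$. Jiang and Xu \cite{JX} showed that integral Aleksandrov--Bakelman--Pucci estimates can fail for even kernels comparable to the isotropic one. So such estimates are not available in the class \eqref{op}. To our knowledge, Theorem \ref{mainthm} (i) is the first regularity result for this whole class with a purely singular $\nu$.

The number $D_*$ has a simple meaning. By choosing $\kappa$ one can keep the process, most of the time, near a set of dimension slightly above $d(\alpha-1)_+=d-D_*$, but not near a smaller one. One jump from such a set adds at most $\dim S$ dimensions. Regularity holds when this single jump is enough to reach every set of nearly full measure.

Some cases remain open. If $\dim S<D_*$ and $\alpha\ge2d/(d+1)$, which forces $\dim S<2$, we disprove (WH), but we decide (H) and (L) only in the situation of (iv). Apart from (iv), we do not treat measures with $\dim S\ge D_*$ which are not $D_*$-smoothing.

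The proofs borrow several ideas. Convex barriers with prescribed Monge--Amp\`ere measure come from Aleksandrov and Krylov \cite{Kr}, and we improve their exponent by a form of Widman's hole-filling argument. Wolff \cite{W} used local smoothing to show that unions of circles have positive measure, and we use it for a similar purpose. The counterexamples rely on a hierarchical correction of errors, similar in spirit to that of G\'acs \cite{Ga}, and on Markovian projection as in Gy\"ongy \cite{Gy}.

Section 2 contains two standard facts. Part (i) of Theorem \ref{mainthm} is proved in Section 3. In Section 4 we construct a process which stays close to a lattice at every scale. Section 5 turns it into the examples of parts (ii)--(iv) and ends with the proof of Corollary \ref{cones}.

\section{Preliminaries}

The letters $c,C$ denote positive constants which may change from line to line. We have
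$$
\calM^-f(x)=\frac12\int\big(\delta_f(x,z)_+-\Lambda\,\delta_f(x,z)_-\big)\,\nu(dz).
$$
This is defined, with values in $(-\infty,\infty]$, whenever $\delta_f\ge-C(|z|^2\wedge1)$. The operator $\calM^-$ is superadditive, positively homogeneous and translation invariant, and it scales with order $\alpha$. By Jensen's inequality $\calM^-(f*g)\ge(\calM^-f)*g$ for integrable $g\ge0$.

As in \cite{CS}, $\calM^-u\le K$ in an open set $\Omega$ means the following. If a $C^2$ function touches $u$ from below at $x_0\in\Omega$ in a ball around $x_0$, then its extension $\tilde u$ by $u$ outside this ball satisfies $\calM^-\tilde u(x_0)\le K$. The inequality $\calM^+u\ge-K$ means $\calM^-(-u)\le K$.

\begin{lemma}\label{touch}
Let $\calM^-u\le0$ in $\Omega$ and $\psi\in C_b^2(\Rd)$. If $v=u-\psi$ attains its minimum over $\Rd$ at $x_0\in\Omega$, then
$$
\calM^-\psi(x_0)+\int\big(v(x_0+z)-v(x_0)\big)\,\nu(dz)\le0 .
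$$
\end{lemma}
\begin{proof}
Take $\tilde u=\psi+v(x_0)+(v-v(x_0))\one_{B(x_0,r)^c}$, use superadditivity and let $r\to0$.
\end{proof}

\begin{lemma}\label{implications}
\textup{(WH)} implies \textup{(H)}, and \textup{(H)} implies \textup{(L)}.
\end{lemma}
\begin{proof}
This is the usual iteration, cf.\ \cite{CS}. Suppose that $v$ satisfies both inequalities of (H) in $B_4$, that $|v|\le1$ in $B_4$, and that $|v(x)|\le2|x|^\gamma-1$ outside $B_4$. Changing the sign if necessary, we have $v\ge0$ on half of $B_1$. In $B_2$,
$$
\calM^-(1+v)_+\le K+\Lambda\int_{|z|\ge2}\big(2(2|z|)^\gamma-2\big)\,\nu(dz),
$$
and the right side tends to $0$ as $K,\gamma\to0$. So for small $K$ and small $\gamma<\alpha$, (WH) gives $\operatorname{osc}_{B_1}v\le2-c\le2\cdot4^{-\gamma}$. Now translate, dilate and normalize $u$ so that $|u|\le1$ in $\Rd$ and the inequalities hold in $B_4$ with small $K$. Applying the above to $4^{k\gamma}(u(4^{-k}\cdot)-\mathrm{const})$, we obtain inductively nested intervals of lengths $2\cdot4^{-k\gamma}$ which contain $u(B_{4^{1-k}})$. This gives (H). To get (L), apply (H) to $u(R\,\cdot)$ and let $R\to\infty$.
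\end{proof}

\section{Weak Harnack inequality}

In this section the constants depend on $\nu$ and $\Lambda$. The key step is a substitute for the Aleksandrov--Bakelman--Pucci estimate, valid for every $\nu$, in which the right side is averaged at a scale $r$. It loses a power of $r$. The smoothing property recovers this power after one jump.

\begin{proposition}\label{barrier}
There is $\eps>0$ with the following property. For $p\in[d,\infty)$, $n\ge0$, $r=2^{-n-1}$ and $0\le f\in L^p(\Rd)$ there is $\zeta\in C_b^\infty(\Rd)$ such that
$$
\|\zeta\|_\infty\le A,\qquad \calM^-\zeta(x)\ge r^{-d}\int_{B(x,r)}f\;-A\quad(x\in\Rd),\qquad\text{where } A=Cr^{-(D_*-\eps)/p}\|f\|_p .
$$
\end{proposition}

\begin{proof}
It is enough to prove the assertion for one exponent $p_1\le d$. Indeed, put $t=r^{-(D_*-\eps)/p}\|f\|_p$. Then $r^{-(D_*-\eps)/p_1}\|f\one_{f>t}\|_{p_1}\le t$, so the barrier for $f\one_{f>t}$ also serves for $f$.

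\medskip
\textbf{Case 1.} $\alpha<1$. Here $D_*=d$, and we take $p_1=1$.

Let $0\le\chi\le1$ be smooth, equal to $1$ on $\{1\le|x|\le3\}$ and supported in $\{1/2\le|x|\le4\}$. Then $\calM^-\chi\ge c$ for $|x|<1/2$, $\calM^-\chi\ge0$ for $|x|\ge4$, and $\calM^-\chi\ge-C$ everywhere. For $\eps\le\alpha/2$ put $w(x)=\sum_{k=0}^n2^{(\eps-\alpha)k}\chi(2^kx)$, so that $0\le w\le C$. Given $x$, let $l$ be the number of $k\in\{0,\dots,n\}$ with $2^k|x|<1/2$. Only $k=l,l+1,l+2$ can give negative contributions, so
$$
\calM^-w(x)\ge c\,\frac{2^{\eps l}-1}{2^\eps-1}-C2^{\eps l},
$$
with $c,C$ independent of $\eps$. For a small fixed $\eps$ this is at least $2^{\eps l}-C'$. Hence $\calM^-w\ge r^{-\eps}\one_{B_r}-C'$, and we take $\zeta=r^{\eps-d}\,w*f$.

\medskip
\textbf{Case 2.} $\alpha\ge1$. Here $D_*=d(2-\alpha)$, and we take $p_1=d$.

Choose linearly independent vectors of length $3/4$ in $S$, small balls $V_1,\dots,V_d\subset\{1/2<|z|<1\}$ around them, and $R_0\ge\sqrt d$, such that the convex hull of $\pm w_1,\dots,\pm w_d$ contains $B_{2/R_0}$ whenever $w_i\in V_i$. We claim that for convex $\psi:\Rd\to\R$ and $\rho>0$,
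\begin{equation}\label{convex}
\int_{R_0\rho/2<|z|\le R_0\rho}\delta_\psi(x,z)\,\nu(dz)\ge c\rho^{1-\alpha}\,|\partial\psi(B(x,\rho))|^{1/d}.
\end{equation}
Subtracting an affine function, we may assume that $\psi\ge0=\psi(x)$. Let $H=\sup_{B(x,2\rho)}\psi$. Subgradients on $B(x,\rho)$ have length at most $H/\rho$, so $|\partial\psi(B(x,\rho))|^{1/d}\le CH/\rho$. By convexity $H\le\sum_i\delta_\psi(x,R_0\rho w_i)$. Averaging over $w_i\in V_i$ with respect to $\nu$ and scaling gives \eqref{convex}.

For $l\in\Z$ put $a_l(x)=2^{-l(1-\alpha)}\|f\|_{L^d(B(x,2^{-l}))}$. For $y\in\Z^d$ let $f_y=f\one_{B(y,\sqrt d+1)}$ and $m_y=\|f_y\|_d$. By Brenier's theorem \cite{Br} there is a convex function $\psi_y$ on $\Rd$, with Lipschitz constant at most $Cm_y$, whose gradient maps $f_y^d\,dx$ to the Lebesgue measure on the centred ball of volume $m_y^d$. In particular $|\partial\psi_y(B)|\ge\int_Bf_y^d$ for every ball $B$. Adding a constant, we have $0\le\psi_y\le Cm_y$ on $B(y,3R_0)$.

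Multiply $\psi_y$ by a translate of a fixed cutoff, equal to $1$ on $B(y,2R_0)$ and supported in $B(y,3R_0)$. The product is nonnegative, and its second differences are at least $-Cm_y(|z|^2\wedge1)$. They are nonnegative at $x\notin B(y,3R_0)$, and they equal $\delta_{\psi_y}(x,z)$ if $|x-y|\le\sqrt d$ and $|z|\le R_0$. Let $\zeta_0$ be the sum of these products over $y$. By \eqref{convex} with $\rho=2^{-l}$, $l\ge0$, we get the case $k=0$ of
\begin{equation}\label{zetak}
0\le\zeta_k\le C2^{-k}\|f\|_d,\qquad \calM^-\zeta_k\ge c\sum_{l\ge k}a_l-Ca_{k-k_0},
\end{equation}
where $k_0$ depends only on $R_0$. For $k\ge1$ we construct $\tilde\zeta_0$ from $2^{-k}f(2^{-k}\cdot)$ and put $\zeta_k=2^{-k}\tilde\zeta_0(2^k\cdot)$. This gives \eqref{zetak} for all $k\ge0$.

Let $\eps\le1/2$ and $w=\sum_{k=0}^n2^{\eps k}\zeta_k$. Then $0\le w\le C\|f\|_d$. In the resulting lower bound for $\calM^-w$, the coefficient of $a_l$ is positive for $l>n$. For $0\le l\le n$ it is at least
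$$
c\,\frac{2^{\eps l}-1}{2^\eps-1}-C2^{k_0}2^{\eps l}.
$$
For a small fixed $\eps$ this exceeds $2^{\eps l}$ for all $l\ge l_0$, where $l_0$ is a constant. The terms with $-k_0\le l<l_0$ are bounded by $C\|f\|_d$. By H\"older's inequality,
$$
\calM^-w(x)\ge2^{\eps n}a_n(x)-C\|f\|_d\ge cr^{2-\alpha-\eps}\,r^{-d}\int_{B(x,2r)}f\;-C\|f\|_d .
$$
We mollify $w$ with a smooth probability density supported in $B_r$ and multiply it by $c^{-1}r^{-(2-\alpha-\eps)}$. This gives the assertion with $d\eps$ in place of $\eps$.
\end{proof}

\begin{lemma}\label{growth}
Let $\nu$ be $D_*$-smoothing. There are $R\ge1$ and $\eta\in(0,1)$ such that if $u\ge0$ in $\Rd$, $\calM^-u\le0$ in $B_R$ and $|\{u<1\}\cap B_{3R}|\le\eta$, then $u(0)\ge1/12$.
\end{lemma}

\begin{proof}
Take $\eps$ from Proposition \ref{barrier}, and take $\nu_1$ and $p$ from \eqref{smoothing} with $D=D_*$ and $\eps/2$. Interpolating with the trivial $L^\infty$ bound, we may assume that $p\ge d$. Let $m_1=\nu_1(\Rd)$. Choose $R$ so large that $\supp\nu_1\subset B_R$ and some $w\in C_c^\infty(B_R)$ satisfies $0\le w\le w(0)=1$ and $\calM^-w\ge-m_1/4$.

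Take $e\in C_c^\infty(\{u<1\}\cap B_{3R})$ with $0\le e\le1$ and $e=1$ on $\{u\le1/2\}\cap\overline{B}_{2R}$. Put $F=\nu_1*e$ and $F_j=\Phi_j*F$. The series $\sum F_j$ converges to $F$ uniformly. Let $r=2^{-j-1}$ and $\Theta_r(x)=r^{-d}(1+|x|/r)^{-d-1}$. Since $\widehat F_j$ is supported in $B_{C/r}$, the function $f_j=C|F_j|*\Theta_r$ satisfies
$$
|F_j(x)|\le r^{-d}\int_{B(x,r)}f_j,\qquad \|f_j\|_p\le C2^{-j(D_*-\eps/2)/p}\eta^{1/p}.
$$
Proposition \ref{barrier} applies to $f_j$ with $A\le C2^{-j\eps/(2p)}\eta^{1/p}$, which is summable in $j$. Adding sufficiently many of these barriers, we obtain $\zeta\in C_b^\infty(\Rd)$ with
$$
\|\zeta\|_\infty\le C\eta^{1/p},\qquad\calM^-\zeta\ge F-C\eta^{1/p}.
$$
Fix $\eta$ so that $C\eta^{1/p}\le\min(1/8,m_1/4)$.

Suppose that $u(0)<1/12$, and let $v=u-(w+\zeta)/6$. Then $v(0)<-3/48$, while $v\ge-1/48$ outside $B_R$. So $v$ has a negative global minimum at some $x_0\in B_R$. For $y\in B_{2R}$ we have $v(y)-v(x_0)\ge(1-e(y))/6$, because $e(y)<1$ implies $v(y)\ge1/2-9/48$. Lemma \ref{touch} and the symmetry of $\nu$ give
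$$
0\ge\frac16\Big(-\frac{m_1}4+F(x_0)-\frac{m_1}4\Big)+\frac16\big(m_1-F(x_0)\big)=\frac{m_1}{12},
$$
which is absurd.
\end{proof}

\begin{lemma}\label{spread}
For every $\rho\in(0,1)$ there are $c,R_1>0$ such that if $u\ge0$ in $\Rd$, $\calM^-u\le0$ in $B_{R_1}$ and $u\ge1$ on $B_\rho$, then $u\ge c$ on $B_{2d}$.
\end{lemma}

\begin{proof}
Every point of $B_{2d}$ is a sum of $d$ vectors from $S\cap\overline B_{C}$. So it is enough to show that $u\ge1$ on $B(y,\rho)$ implies $u\ge t$ on $B(y+z,\rho/4)$ for $z\in S\cap\overline B_C$, with $t=t(\rho)\in(0,1/2)$, provided that $B(y+z,\rho)\subset B_{R_1}$. Let $w$ be a cutoff supported in $B(y+z,\rho/2)$ and equal to $1$ on $B(y+z,\rho/4)$. If $u-tw$ had a negative minimum, Lemma \ref{touch} would give $\frac12\nu(B(-z,\rho/2))\le C(\rho)t$. By compactness the left side is bounded below uniformly in $z$. So this is impossible for small $t$.
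\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (i)]
By Lemma \ref{implications} we only need (WH). The function $w=(1-|x|^2/16)_+$ satisfies $\delta_w(x,z)<0$ for $x\in B_2$ and $z\neq0$, and $\calM^+w\le-c$ in $B_2$. Adding $Kw/c$ to $u$, we may assume that $K=0$.

Let $Q_1$ be the centred unit cube. Fix $\rho$ such that $B(x,3R\rho)\subset Q_1$ for $x\in B_\rho$, and put $\eta_0=\eta\rho^d$. If $u\ge0$ is a supersolution in a large ball and $|\{u<1\}\cap Q_1|\le\eta_0$, then the rescaled Lemma \ref{growth} gives $u\ge1/12$ on $B_\rho$. By Lemma \ref{spread}, $u\ge c$ on $3Q_1$. Hence there are $M,R_2>1$ such that for every $t>0$ and every cube $Q$ with $\calM^-u\le0$ in $R_2Q$,
$$
|\{u>Mt\}\cap Q|>(1-\eta_0)|Q|\quad\Longrightarrow\quad u>t\ \text{ on }3Q .
$$
The Calder\'on--Zygmund decomposition \cite[Lemma 4.2]{CC} now gives $|\{u>M^kt\}\cap Q|\le(1-\eta_0)^k|Q|$ for $k\ge1$ and $t>\inf_Qu$. Therefore $(|Q|^{-1}\int_Qu^\eps)^{1/\eps}\le C\inf_Qu$ for some $\eps>0$. This also shows that the infima of $u$ over two overlapping such cubes are comparable. Covering $\overline B_1$ by a fixed finite family of overlapping cubes with $R_2Q\subset B_2$, we get (WH).
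\end{proof}

\section{A process which stays close to lattices}

After a linear change of variables we may assume that the standard basis $e_1,\dots,e_d$ lies in $S$. In the situation of (iv) we use the basis given there. We shall add to the stable process extra jumps which regularly round its position to a lattice, at each of the scales $b,b^2,\dots$. These jumps have to be symmetric, so rounding at one scale disturbs the next one. Lemma \ref{osc} shows that the disturbance stays small. Proposition \ref{key} then says that, after its long jumps are subtracted, the process is close to almost all of the lattices.

Fix $s\in((\alpha-1)_+,1)$, $\alpha'\in(0,\alpha)$ and $p_0\ge1$. Choose $s'\in((\alpha-1)_+,s)$ and $\beta\in(1,2]$ with $\alpha'':=\beta\alpha'<\alpha$. Put $P=4p_0\beta/(\beta-1)$, and fix integers
$$
p>\frac{3P}{s-s'},\qquad L\ge\frac{2p+1}{\alpha-\alpha''}.
$$
Let $b=2^m$ be large. \emph{In this section the constants $c,C$ do not depend on $b$.} Put
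\begin{gather*}
\lambda=b^{p+1},\qquad\theta=b^{-2-p(L+4)},\qquad\eps_1=\big(2dm(L+2)b^{L+1}\big)^{-1},\\
r_j=b^j,\qquad\rho_j=b^sr_{j-1},\qquad\tau_j=\theta r_j^\alpha .
\end{gather*}
For a sequence $h=(h_j)_{j\ge1}$ in $\Rd$ let $\Gamma_j=h_j+r_j\Z^d$. All estimates below are uniform in $h$.

\subsection{Construction}
Let $Z$ be the symmetric L\'evy process with generator $\calL^1$ and $Z_0=0$. For each level $j\ge1$ take a Poisson process $\Pi_j$ of rate $\lambda/\tau_j$ and a variable $U_j$ uniform on $[0,\tau_j)$. All these are independent, and the $U_j$ are included in $\calF_0$. The intervals $(U_j+n\tau_j,U_j+(n+1)\tau_j]$, $n\ge0$, are the \emph{periods} of level $j$. We define
$$
X=X^h=Z+\sum_{j\ge1}M^j,
$$
where $M^j$ is a sum of jumps made by the following rule.

At the beginning $t$ of a period of level $j$, set a counter $q=\lfloor(X_t-h_j)/r_{j-1}\rfloor\in\Z^d$. At each point of $\Pi_j$ in this period, do nothing if $q\in b\Z^d$. Otherwise take the first $i$ with $q_i\notin b\Z$, and let $2^v$ be the largest power of $2$ dividing $q_i$. Choose a fair sign $\pm$ and replace $q_i$ by $q_i\pm2^v$. Let $M^j$ jump by $\pm w$, where $w$ is drawn from $\nu$ conditioned on $B(2^vr_{j-1}e_i,\eps_1r_{j-1})$.

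Since $\sum_j\lambda/\tau_j<\infty$, the process is well defined. Each step increases $v$, so after at most $dm$ steps $q\in b\Z^d$. We then say that the counter has \emph{finished}. The jumps of $M^j$ have lengths in $[r_{j-1}/2,r_j]$, and the variation of $M^j$ over a period is at most $2dr_j$. Each $q_i$ is a martingale which stays between two consecutive multiples of $b$, so its variance is at most $b$ times its initial distance from $b\Z$. Therefore $M^j$ is a martingale, and for a period starting at $t$,
\begin{equation}\label{variance}
\E\big[|M^j_{t+\tau_j}-M^j_t|^2\,\big|\,\calF_t\big]\le Cr_j\big(\dist(X_t,\Gamma_j)+r_{j-1}\big).
\end{equation}

The jump measure of $X$ has the compensator $(1+k_t(z))\,\nu(dz)\,dt$, where $k_t\ge0$ is predictable, even, and zero for $|z|<1/2$. We have $\nu(B(2^vr_{j-1}e_i,\eps_1r_{j-1}))=r_{j-1}^{-\alpha}\nu(B(2^ve_i,\eps_1))>0$, and at most two levels contribute to a given $z$. Hence
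\begin{equation}\label{Lambda}
1+k_t(z)\le\Lambda
\end{equation}
for some finite $\Lambda$, which depends on $b$ but not on $h$. Summing the rates of the levels with $r_j>R$, we also get
\begin{equation}\label{tail}
\int_{|z|>R}(1+k_t(z))\,\nu(dz)\le C\frac\lambda\theta R^{-\alpha},\qquad R>0 .
\end{equation}

Let $Z^{(j)}$ be $Z$ with its jumps longer than $r_{j-1}$ removed, and let $Y^j=Z^{(j)}+\sum_{k<j}M^k$. Let $J_j(t,t')$ be the sum of the jumps of $X$ in $(t,t']$ which are longer than $r_{j+L}$. If a period of level $j$ starts at $t$, contains $t'$, and its counter has finished by time $t'$, then
\begin{equation}\label{round}
\dist\big(X_{t'}-J_j(t,t'),\Gamma_j\big)\le Cr_{j-1}+|Y^j_{t'}-Y^j_t|+\sum_{t<u\le t'}|\Delta Z_u|\,\one_{\{r_{j-1}<|\Delta Z_u|\le r_{j+L}\}} .
\end{equation}
Indeed, $X_t+M^j_{t'}-M^j_t$ is within $Cr_{j-1}$ of $\Gamma_j$. It remains to account for the jumps of levels $k>j$ which are not longer than $r_{j+L}$. For them $k\le j+L+1$, so there are at most $2dm(L+1)$ such jumps. Each of them is within $\eps_1r_{j+L}$ of $r_j\Z^d$, and the total error is at most $r_{j-1}$.

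\subsection{Moment estimates}

\begin{lemma}\label{osc}
Let $O_j(t)=\sup_{0\le u\le\tau_j}|Y^j_{t+u}-Y^j_t|$. If $b$ is large, then for all $j\ge1$ and all $\calF_0$-measurable times $t$,
$$
\E[O_j(t)^p\,|\,\calF_t]\le(b^{s'}r_{j-1})^p .
$$
\end{lemma}

\begin{proof}
We use induction on $j$. All norms are conditional on $\calF_t$. Since $\tau_jr_{j-1}^{-\alpha}=\theta b^\alpha\le1$, the standard moment inequality for L\'evy martingales shows that $Z^{(j)}$ contributes at most $Cr_{j-1}$ to $\|O_j(t)\|_p$.

Let $k<j$, and let $(u,u']$ be a period of level $k$ with $u\ge t$. Consider the event that in this period $\Pi_k$ has at least $dm$ points, $Z$ has no jump longer than $r_{k-1}$, and $X$ has no jump longer than $r_{k+L}$. By \eqref{tail} its complement has conditional probability at most
$$
dm/\lambda+C\theta b^\alpha+C\lambda b^{-\alpha L}\le Cb^{-p}.
$$
On this event \eqref{round} gives $\dist(X_{u'},\Gamma_k)\le Cr_{k-1}+O_k(u)$. The distance never exceeds $\sqrt d\,r_k$. By the induction hypothesis,
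\begin{equation}\label{enddist}
\|\dist(X_{u'},\Gamma_k)\|_p\le Cb^{s'}r_{k-1}.
\end{equation}

The interval $[t,t+\tau_j]$ contains at most $b^{\alpha(j-k)}$ periods of level $k$. The first of them and the incomplete periods contribute at most $Cr_k$ to the oscillation of $M^k$. To each of the others we can apply \eqref{variance} and \eqref{enddist}. We use Burkholder's inequality \cite[Theorem 21.1]{Bu}: for martingale differences $D_n$ with conditional second moments $v_n$,
$$
\Big\|\max_n|D_1+\dots+D_n|\Big\|_p\le C\Big\|\sum_nv_n\Big\|_{p/2}^{1/2}+C\Big\|\max_n|D_n|\Big\|_p .
$$
It shows that $M^k$ contributes at most $Cr_k\big(b^{(\alpha(j-k)+s'-1)/2}+1\big)$ to $\|O_j(t)\|_p$. Since $\alpha<2$, summation over $k<j$ gives
$$
\|O_j(t)\|_p\le Cr_{j-1}\big(b^{(\alpha+s'-1)/2}+1\big),
$$
with $C$ independent of $j$. As $s'>\alpha-1$ and $s'>0$, this is at most $b^{s'}r_{j-1}$ for large $b$.
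\end{proof}

Now fix $N\ge1$ and $T\in[\tau_N,\tau_{N+1})$. Divide $(0,T]$ into the intervals
$$
I_1=(T-\tau_1,T],\qquad I_i=(T-\tau_i,T-\tau_{i-1}]\quad(2\le i\le N),\qquad I_{N+1}=(0,T-\tau_N].
$$
Note that $|I_i|\le\tau_i$. Define the set of \emph{long jumps} and the normalized remainder by
$$
\calB=\{(i,t):\ t\in I_i,\ |\Delta X_t|>r_{i+L}\},\qquad W=\frac1{r_{N+1+L}}\Big|X_T-\sum_{(i,t)\in\calB}\Delta X_t\Big| .
$$
For $j\le N$ let $t_j\ge T-\tau_j$ be the beginning of the period of level $j$ containing $T$, and let $J_j=J_j(t_j,T)$. Every jump counted in $J_j$ is a long jump $(i,t)$ with $i\le j$. The set of \emph{defective} levels is
$$
\calD=\{j\le N:\ \dist(X_T-J_j,\Gamma_j)>\rho_j\}.
$$
We shall often use the elementary bound
\begin{equation}\label{elem}
\sum_{n\ge0}\min(1,yb^{-n})\le3+\log_by,\qquad y\ge1 .
\end{equation}

\begin{proposition}\label{key}
There is $C$ such that for all large $b$ and all $h$, $N$, $T$ as above,
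$$
\E\Big[(1+W)^2\,b^{p_0(\#\calD+\#\calB)}\prod_{(i,t)\in\calB}\Big(\frac{|\Delta X_t|}{r_i}\Big)^{\alpha'}\Big]\le C^N .
$$
\end{proposition}

\begin{proof}
We first estimate $\#\calD$. Let $\calD_0$ be the set of $j\le N$ such that $\Pi_j$ has fewer than $dm$ points in $(t_j,T]$. Put
$$
\calZ=\{(i,t):\ i\le N,\ t\in I_i,\ |\Delta Z_t|>r_{i-1}\},\qquad \eta_i=\frac{16}{\rho_i}\sup_{u\in I_i}|Y^i_u-Y^i_{T-\tau_i}|\quad(i\le N).
$$
Let $j\in\calD\setminus\calD_0$. We apply \eqref{round} on $(t_j,T]$ and split the increment of $Y^j$ among $I_1,\dots,I_j$. On $I_i$ the process $Y^j-Y^i$ consists of jumps from $\calZ$ and of the $M^k$ with $i\le k<j$. A given $M^k$ appears in this way only on $(T-\tau_k,T]$, where its variation is at most $4dr_k$. Hence
$$
\rho_j<Cr_{j-1}+\frac18\sum_{i\le j}\eta_i\rho_i+\sum_{(i,t)\in\calZ}|\Delta Z_t|\,\one_{\{|\Delta Z_t|\le r_{j+L}\}}.
$$
For large $b$, the first term and the terms with $\eta_i\le1$ add up to at most $\rho_j/2$. It follows that
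$$
1\le\sum_{i\le j:\ \eta_i>1}\min(1,\eta_ib^{i-j})+\sum_{(i,t)\in\calZ}\min\Big(1,\frac{|\Delta Z_t|}{r_{j-1}}\Big)\one_{\{|\Delta Z_t|\le r_{j+L}\}}.
$$
Summing over $j$ and using \eqref{elem}, we get
\begin{equation}\label{defects}
\#\calD\le\#\calD_0+H+(L+4)\#\calZ,\qquad\text{where } H=\sum_{i:\ \eta_i>1}(3+\log_b\eta_i).
\end{equation}

Next we bound five expectations. The events $\{j\in\calD_0\}$ are independent. Since $T-t_j$ is uniform on $(0,\tau_j]$ and independent of $\Pi_j$, each has probability at most $dm/\lambda\le db^{-p}$. Thus $\E\, b^{P\#\calD_0}\le(1+d)^N$.

By Lemma \ref{osc} and the choice of $p$, for large $b$,
$$
\E\big[b^{3P}\eta_i^P\one_{\{\eta_i>1\}}\,\big|\,\calF_{T-\tau_i}\big]\le b^{3P}(16b^{s'-s})^p\le1 .
$$
The intervals $I_i$ are disjoint, so successive conditioning gives $\E\, b^{PH}\le2^N$.

The variable $\#\calZ$ is Poisson with mean at most $CN\theta b^\alpha$. By the choice of $\theta$, $\E\, b^{P(L+4)\#\calZ}\le e^{CN}$.

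For $t\in I_i$ let $F_t(z)=b^{\beta p_0}(|z|/r_i)^{\alpha''}$ if $|z|>r_{i+L}$, and $F_t(z)=1$ otherwise. By \eqref{tail} and the choice of $L$,
$$
\int_{I_i}\int(F_t(z)-1)(1+k_t(z))\,\nu(dz)\,dt\le C\lambda\, b^{p-(\alpha-\alpha'')L}\le C .
$$
The product $\prod_{u\le t}F_u(\Delta X_u)$, divided by the exponential of the same integral over $(0,t]$, is a nonnegative local martingale. Therefore
$$
\E\Big[b^{\beta p_0\#\calB}\prod_{(i,t)\in\calB}(|\Delta X_t|/r_i)^{\beta\alpha'}\Big]\le e^{C(N+1)}.
$$

Finally, as $k_t$ is even, $X$ without its long jumps is a martingale on $[0,T]$. Its jumps are bounded by $r_{N+1+L}$. By \eqref{tail} its predictable quadratic variation is at most $C\lambda b^{-\alpha L}\sum_{i\le N+1}r_{i+L}^2\le Cr_{N+1+L}^2$. So every moment of $W$ is bounded by a constant.

Now we use \eqref{defects} and H\"older's inequality, with the exponent $\beta$ for the factor involving $\calB$ and the exponent $4\beta/(\beta-1)$ for each of the other four.
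\end{proof}

\section{Counterexamples}

The process $X^h$ is not Markov. We first show that only its occupation measure matters. Then we choose the shifts $h$ at random and estimate this measure by Proposition \ref{key}.

\subsection{From occupation measures to harmonic functions}
In this subsection the constants may depend on $b$. Fix a probability density $\varphi\in C_c^\infty(B_1)$ and a variable $\xi$ with this density, independent of everything else. Put
$$
G(dy)=\int_0^\infty\p(X^h_t\in dy)\,dt,\qquad g=g^h=G*\varphi,\qquad\text{so that}\quad\int_Ag=\int_0^\infty\p(X^h_t+\xi\in A)\,dt .
$$
The density $p_t$ of $Z_t$ is smooth and positive. With a fixed positive probability no $\Pi_j$ has a point in $(t,t+1]$. Hence $G\ge c\,G*p_1$, which gives
\begin{equation}\label{gharnack}
G(B(x,2))\le Cg(x),\qquad g(y)\le Cg(x)\quad\text{for }|x-y|\le1 .
\end{equation}
So either $g\equiv\infty$, or $g$ is finite, positive and smooth, and each of its derivatives is bounded by a multiple of $g$.

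Let $\kappa=1+k$ be smooth and satisfy \eqref{op}, with $k=0$ for $|z|<1/2$. Put $c_0=\Lambda\,\nu(|z|\ge1/2)$ and
$$
\calK f(x)=c_0f(x)+\int\big(f(x+z)-f(x)\big)k(x,z)\,\nu(dz),\qquad \calR f=\int_0^\infty e^{-c_0t}p_t*f\,dt .
$$
Then $\calK$ is a bounded positive kernel and $\calL^\kappa=\calL^1-c_0+\calK$. As a bounded perturbation of $\calL^1$, this operator generates a conservative Feller semigroup $P_t$, and $\int_0^\infty P_t\,dt=\sum_{n\ge0}\calR(\calK\calR)^n$. Since $\|\nabla p_t\|_1\le Ct^{-1/\alpha}$, the operator $\calR$ gains $\alpha/2$ derivatives in the H\"older--Zygmund scale, while $\calK$ preserves this scale. Consequently, if $u$ is bounded and
\begin{equation}\label{bootstrap}
u=\calR(\calK u+f_1u+f_2),\qquad f_1,f_2\in C_b^\infty(\Rd),
\end{equation}
then $u\in C_b^\infty(\Rd)$ and $\calL^\kappa u+f_1u+f_2=0$. The derivatives of $u$ are bounded in terms of $\kappa$, $\|u\|_\infty$ and the norms of $f_1,f_2$.

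\begin{lemma}\label{projection}
If $g$ is finite, then there is $\kappa$ as above, with $\Lambda$ from \eqref{Lambda}, such that $\int_0^\infty\langle\varphi,P_tf\rangle\,dt\le\langle g,f\rangle$ for all Borel $f\ge0$.
\end{lemma}

\begin{proof}
Define
$$
k(x,z)=\frac1{g(x)}\,\E\int_0^\infty\varphi(x-X_t)\,k_t(z)\,dt .
$$
By \eqref{Lambda} and \eqref{gharnack}, $\kappa=1+k$ is smooth and satisfies \eqref{op}. Let $0\le f\in C_c^\infty(\Rd)$ and $F=\calR f$, so that $\calL^1F=c_0F-f$. Let $\calK_t$ be defined as $\calK$, with $k_t(z)$ in place of $k(x,z)$. By It\^o's formula,
$$
\E\int_0^Tf(X_t+\xi)\,dt=\langle\varphi,F\rangle-\E F(X_T+\xi)+\E\int_0^T\calK_tF(X_t+\xi)\,dt .
$$
Since $F$ vanishes at infinity and $g$ is locally integrable, $\E F(X_T+\xi)\to0$ along a sequence $T\to\infty$. By monotone convergence, $\langle g,f\rangle=\langle\varphi,\calR f\rangle+\langle g,\calK\calR f\rangle$. This identity of measures extends to Borel $f\ge0$. Iterating it, we get $\langle g,f\rangle\ge\sum_n\langle\varphi,\calR(\calK\calR)^nf\rangle$.
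\end{proof}

\begin{lemma}\label{criteria}
(a) If $\int_Eg^h<\infty$ for some $h$ and some Borel set $E$ with $\limsup_{R\to\infty}|E\cap B_R|/|B_R|>0$, then the conclusion of Theorem \ref{mainthm} (ii) holds.

(b) If $\int_{U^c}g^{h^+}+\int_Ug^{h^-}<\infty$ for some $h^+,h^-$ and some Borel set $U$, then the conclusion of Theorem \ref{mainthm} (iii) holds.
\end{lemma}

\begin{proof}
(a) The function $g$ is finite. Take $\kappa$ from Lemma \ref{projection}, and let $\tilde X$ be the corresponding Markov process. Let $f=\one_E*\varphi$. By \eqref{gharnack}, $\langle g,f\rangle<\infty$. Put
$$
u(x)=1-\E^x\exp\Big(-\int_0^\infty f(\tilde X_t)\,dt\Big).
$$
The function $1-u$ is invariant under the Feynman--Kac semigroup of $\calL^\kappa-f$, so it solves \eqref{bootstrap} with $f_1=-f$ and $f_2=0$. Hence $u\in C_b^\infty(\Rd)$ and $\calL^\kappa u=-f(1-u)\le0$. We have $\langle\varphi,P_Tu\rangle\le\int_T^\infty\langle\varphi,P_tf\rangle\,dt\to0$ as $T\to\infty$, so $\inf u=0$. On the other hand,
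$$
u(x)\ge c\int_0^1P_tf(x)\,dt\ge c\int_0^1e^{-c_0t}p_t*f(x)\,dt\ge c\,|E\cap B(x,1)| ,
$$
which gives the assertion about averages.

(b) Write $g^\pm=g^{h^\pm}$. If $g^+\equiv\infty$, then $|U^c|=0$ and $\int_Ug^-=\int g^-=\infty$. So $g^+$ is finite, and likewise $g^-$. Let $\kappa^\pm$ and $P^\pm_t$ be given by Lemma \ref{projection}. Put $\chi=\chi_0(\log(g^+/g^-))$, where $\chi_0$ is smooth and increases from $0$ on $(-\infty,-1]$ to $1$ on $[1,\infty)$. Then $\chi\in C_b^\infty(\Rd)$ and
\begin{equation}\label{overlap}
\langle g^+,1-\chi\rangle+\langle g^-,\chi\rangle\le C\int\min(g^+,g^-)<\infty .
\end{equation}
Let $\kappa=\chi\kappa^++(1-\chi)\kappa^-$, with the semigroup $P_t$. For $\vartheta\in(0,1)$ the function $u_\vartheta=\vartheta\int_0^\infty e^{-\vartheta t}P_t\chi\,dt$ solves \eqref{bootstrap} with $f_1=-\vartheta$ and $f_2=\vartheta\chi$. Along a sequence $\vartheta\to0$ these functions converge locally uniformly to some $u\in C_b^\infty(\Rd)$ with $\calL^\kappa u=0$.

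Since $|(\calL^{\kappa^+}-\calL^\kappa)f|\le C(1-\chi)\|f\|_\infty$, Duhamel's formula gives, for all $t,T>0$,
$$
|\langle\varphi,P_T^+(P_t^+\chi-P_t\chi)\rangle|\le C\int_T^\infty\langle\varphi,P_v^+(1-\chi)\rangle\,dv=:\eps(T).
$$
By Lemma \ref{projection} and \eqref{overlap}, the function $v\mapsto\langle\varphi,P_v^+(1-\chi)\rangle$ is integrable. So $\eps(T)\to0$ as $T\to\infty$, and the Abel means in $t$ of $\langle\varphi,P_{T+t}^+\chi\rangle$ tend to $1$. Thus $\langle\varphi,P_T^+u\rangle\ge1-\eps(T)$, whence $\sup u=1$. In the same way $\inf u=0$.
\end{proof}

\subsection{Choice of the shifts}
From now on the constants are again independent of $b$. We write $\mathbf E$ and $\mathbf P$ for the average and the probability with respect to the random shifts.

\begin{proof}[Proof of Theorem \ref{mainthm} (ii) and (iii)]
Choose $D$, $s$ and $a$ such that
$$
\dim S<D<d(1-s)<D_*,\qquad \frac{\alpha}{d(1-s)}<a<\frac\alpha D .
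$$
Then $(\alpha-1)_+<s<1$ and $a<2$. The extra assumption in (iii) is equivalent to $\alpha<D_*$. In that case we take $D>\alpha$, so that $a<1$. We use Section 4 with $\alpha'=aD$ and $p_0=6d+2$. Let the $h_j$ be independent and uniform on $[0,r_j)^d$.

We shall construct a function $\Psi(x,h)>0$ such that
\begin{equation}\label{Psi}
\mathbf E\,\Psi(x,h)\le1\ \text{ for every }x,\qquad \sup_h\int_{\tau_1}^\infty\E\,\Psi(X^h_T+\xi,h)^{-a}\,dT<\infty .
\end{equation}
It measures how well $x$ can be explained as a point close to all the lattices, moved by a few jumps from $S$.

Let $S_0$ be a maximal $1$-separated subset of $S$. An \emph{$i$-entry} is a pair $(z,A)$ with $z\in r_iS_0$ and $A\subset\{j\ge i:\ r_j\le|z|\}$. Its weight is $c_1(1+|z|/r_i)^{-D}$. For a given $z$ there are at most $2(1+|z|/r_i)^{1/m}$ sets $A$. Since $S$ is a cone, $\#(S_0\cap B_R)\le CR^{D'}$ for $R\ge1$ and some $D'<D$. So we can fix $c_1$, independent of $b$, such that for large $b$ the weights of all $i$-entries add up to at most $1/2$.

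An \emph{$N$-code} $\omega$ assigns to each $i\le N$ a finite, possibly empty, sequence of $i$-entries. Let $\pi(\omega)$ be $2^{-N}$ times the product of the weights of its entries. Then $\sum_\omega\pi(\omega)\le1$. Let $J_j(\omega)$ be the sum of the vectors $z$ over all entries $(z,A)$ of $\omega$ with $j\in A$. Put $v=|B(0,3b^{s-1})|$ and
$$
f_N(x,h)=\sum_\omega\pi(\omega)\prod_{j\le N}\frac12\Big(1+\frac1v\,\one_{\{\dist(x-J_j(\omega),\Gamma_j)\le3\rho_j\}}\Big),\qquad\Psi=\sum_{N\ge1}2^{-N}f_N .
$$
The factors in the product are independent under $\mathbf P$ and have mean at most $1$. This gives the first part of \eqref{Psi}.

Let $T\in[\tau_N,\tau_{N+1})$. With each long jump $(i,t)$, $i\le N$, associate an $i$-entry $(z,A)$, where $|z-\Delta X_t|\le r_i$ and $A$ is the set of those $j\le N$ for which this jump is counted in $J_j$. For such $j$ we have $j\ge i$ and $|z|\ge r_{j+L}-r_i\ge r_j$, as required. This defines a code $\omega$ with
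$$
|J_j(\omega)-J_j|\le\sum_{(i,t)\in\calB:\ i\le j}r_i .
$$
Since $\sum_{j\ge i}\min(1,r_i/\rho_j)\le3$, the right side exceeds $\rho_j$ for at most $3\#\calB$ levels $j$. Also $|\xi|\le\rho_j$. So for $x=X_T+\xi$ at least $N-\#\calD-3\#\calB$ of the indicators corresponding to $\omega$ equal $1$. Keeping only this code, we get
$$
f_N(X_T+\xi,h)\ge4^{-N}v^{-(N-\#\calD-3\#\calB)}\prod_{(i,t)\in\calB}c\Big(\frac{|\Delta X_t|}{r_i}\Big)^{-D}.
$$
For large $b$ we have $b^{-d}\le v<1$ and $c\ge1/b$. Proposition \ref{key} yields
$$
\E\,\Psi(X_T+\xi,h)^{-a}\le C^Nb^{-ad(1-s)N}.
$$
Since $\tau_{N+1}=\tau_1b^{\alpha N}$, $ad(1-s)>\alpha$, and $C$ does not depend on $b$, the second part of \eqref{Psi} holds for large $b$. We fix such a $b$.

To prove (ii), let $E=\{x:\ \Psi(x,h)\le2\}$. By \eqref{Psi}, $\int_Eg^h<\infty$ for every $h$, and $\mathbf E|E\cap B_R|\ge|B_R|/2$. By Fatou's lemma, applied to the complement, $E$ has positive upper density for some $h$. So Lemma \ref{criteria} (a) applies.

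To prove (iii), take independent copies $h^+,h^-$ of $h$, and let $U=\{x:\ \Psi(x,h^+)>\Psi(x,h^-)\}$. By Markov's inequality and $a<1$,
$$
\mathbf P(x\notin U\,|\,h^+)\le\min\big(1,\Psi(x,h^+)^{-1}\big)\le\Psi(x,h^+)^{-a}.
$$
Hence $\mathbf E\int_{U^c}g^{h^+}<\infty$ by \eqref{Psi}. Similarly $\mathbf E\int_Ug^{h^-}<\infty$. So Lemma \ref{criteria} (b) applies for almost every pair $(h^+,h^-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (iv)]
There are nonzero $\ell_1,\dots,\ell_n\in\Z^d$ such that every $z\in S$ is orthogonal to one of them. The point is that a single jump leaves one of the quantities $\ell_l\cdot X$ unchanged. Put $\eta=\min(\alpha,2-\alpha)/2$ and $A=\alpha-\eta/4$. We use Section 4 with $s=1-\eta$, $\alpha'=A$ and $p_0=8$.

Take a point $y$ with $0<|\ell_l\cdot y|<1/4$ for all $l$. Let $V$ be a ball around $y$, so small that for every $l$ the sets $\{0\}$, $\ell_l\cdot V$ and $-\ell_l\cdot V$ are at positive distances from each other in $\R/\Z$. Let the $h_j^\pm$ be independent and uniform on $\pm r_jV$. Given $x$ and $j$, call an index $l$ \emph{$\pm$matched} if
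$$
\dist\big(\ell_l\cdot(x-h_j^\pm)/r_j,\ \Z\big)\le2|\ell_l|\,b^{-\eta}.
$$
For large $b$ no index is matched with both signs, and no index is matched if $|x|<c_2r_j$, for a constant $c_2\in(0,1)$. Define
$$
\sigma_j^\pm(x)=A\,\one_{\{\text{all $l$ are $\pm$matched}\}}+\frac\eta2\,\one_{\{\text{some $l$ is $\pm$matched}\}},\qquad\sigma_j=\sigma_j^+-\sigma_j^- .
$$
Let $\sigma=\sum_j\sigma_j$, which is a locally finite sum, and $U=\{\sigma>0\}$.

Fix $h^+$ and $T\in[\tau_N,\tau_{N+1})$. Put $x=X^{h^+}_T+\xi$, and let $\mathbf E^-$ be the average over $h^-$ alone. At each level the probability that some index is $-$matched is at most $Cb^{-\eta}$. So for every $j$,
\begin{equation}\label{crude}
\mathbf E^-b^{-\sigma_j(x)}\le1+Cb^{A-\eta/2}\le Cb^{A-\eta/2}.
\end{equation}
Let $j\le N$, and let $n_j$ be the number of jumps counted in $J_j$. Suppose that $j\notin\calD$. If $n_j=0$, all indices are $+$matched and $\sigma_j(x)=A+\eta/2$. If $n_j=1$, then $J_j\in S$, so some index is $+$matched, and $\mathbf E^-b^{-\sigma_j(x)}\le b^{-\eta/2}+Cb^{-\eta}$. Using \eqref{crude} when $n_j\ge2$ or $j\in\calD$, we get in all cases
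$$
\mathbf E^-b^{-\sigma_j(x)}\le Cb^{-A-\eta/2}\,b^{An_j+4\one_{\calD}(j)},\qquad j\le N .
$$
For $j>N$ this average equals $1$ if $|x|<c_2r_j$. Otherwise it is at most $b^A$, by \eqref{crude}.

Let $n'$ be the number of $j>N$ with $|x|\ge c_2r_j$. For such $j$, either $1+Wr_{N+1+L}\ge c_2r_j/2$ or $\sum_\calB|\Delta X_t|\ge c_2r_j/2$. For $b\ge2/c_2$ we therefore obtain, by \eqref{elem},
\begin{align*}
n'+\sum_{j\le N}n_j&\le L+2+\log_b(1+W)+\sum_{(i,t)\in\calB}\ \sum_{j\ge i}\min\Big(1,\frac{2|\Delta X_t|}{c_2r_j}\Big)\\
&\le L+2+\log_b(1+W)+\sum_{(i,t)\in\calB}\Big(4+\log_b\frac{|\Delta X_t|}{r_i}\Big).
\end{align*}
The independence of the $h_j^-$ and Proposition \ref{key} now give
$$
\mathbf E^-\p\big(X_T^{h^+}+\xi\notin U\big)\le\E\,\mathbf E^-b^{-\sigma(x)}\le b^{2(L+2)}C^Nb^{-(\alpha+\eta/4)N}.
$$
For large $b$ this is integrable in $T$. Thus $\mathbf E\int_{U^c}g^{h^+}<\infty$, and by symmetry $\mathbf E\int_Ug^{h^-}<\infty$. We conclude by Lemma \ref{criteria} (b).
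\end{proof}

\begin{proof}[Proof of Corollary \ref{cones}]
Since $D<d$, the inequality $D\ge D_*$ is equivalent to $\alpha\ge2-D/d$. If it holds, we apply Theorem \ref{mainthm} (i). If it does not, then $\alpha<2-2/d<2d/(d+1)$, and we apply (iii).

In (a) we have $\dim S=D:=d-1$, and in (b) we have $\dim S=D:=2$. It remains to check that $\nu$ is $D$-smoothing. Let $\mathsf m_1=\mathsf m$ in (a). In (b) let $\mathsf m_1$ be $\mathsf m$ multiplied by a smooth cutoff in the parameter of the curve. Put $A_tf(x)=\int f(x-ty)\,\mathsf m_1(dy)$ for $x\in\R^{d-1}$. The sharp local smoothing estimate says that for sufficiently large $p$ and every $\eps>0$,
\begin{equation}\label{LS}
\Big(\int_1^2\|A_tf\|_p^p\,dt\Big)^{1/p}\le C2^{-j(D-\eps)/p}\|f\|_p\qquad\text{if }\ \supp\widehat f\subset\{|\xi|\approx2^j\}.
\end{equation}
For spheres this is the wave equation estimate of Wolff \cite{W} and {\L}aba and Wolff \cite{LW}, see also \cite{BD}, combined with the asymptotic expansion of $\widehat{\mathsf m}$. For curves it is due to Ko, Lee and Oh \cite[Theorem 1.3]{KLO}, for $p\ge4(d-1)-2$.

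Take a nonzero $\chi\in C_c^\infty(1,2)$ with $0\le\chi\le1/8$. Let $\nu_1\le\nu$ be the image of $\chi(t)\,dt\,\mathsf m_1(dy)$ under $(t,y)\mapsto(ty,t)$. Then
$$
\nu_1*f(x,x_d)=\int\chi(t)\,A_t[f(\cdot,x_d-t)](x)\,dt,\qquad\widehat\nu_1(\xi,\xi_d)=\int\widehat\chi(\xi\cdot y+\xi_d)\,\mathsf m_1(dy).
$$
Split $\Phi_j*f$ smoothly into a part with $|\xi|\approx2^j$ and a part with $|\xi|\le c2^j$, where $c$ is small. For the first part, \eqref{smoothing} follows from H\"older's inequality in $t$, Fubini's theorem and \eqref{LS}. On the frequency support of the second part we have $|\xi\cdot y+\xi_d|\ge c2^j$. There $\widehat\nu_1$ and its derivatives decay faster than any power of $2^{j}$, so this part satisfies \eqref{smoothing} as well.
\end{proof}

\end{document}
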